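\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newcommand{\EE}{{\cal E}}
\newcommand{\be}{{\bf e}}
\newcommand{\var}{{\rm var}}
\newcommand{\qed}{\ \ \rule{1ex}{1ex}}

\begin{document}
\title{The Relaxation Time of the East Process:\\ An Asymptotic Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The East process is the one-dimensional spin system, reversible for product Bernoulli($p$) measure, in which a site is refreshed only while its left neighbor is occupied. Aldous and Diaconis found the logarithm of its relaxation time $\tau(p)$ up to a factor of $2$ as $p\downarrow0$, and later work found $\tau(p)$ up to a power of $p$. We find $\tau(p)$ up to a factor $1+o(1)$. With $\theta=\log_2(1/p)$, it is
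$2^{\theta^2/2}(2\sqrt2\,\theta/\pi e)^\theta\,\theta^{1/2+\pi^2/8}$
times a continuous periodic function of $\theta+\log_2\theta$ and a continuous periodic function of $\log_2\theta$. The proof compares the East process in both directions, with asymptotically no loss, with long-range processes whose rates come from a harmonic-mean recursion.
\end{abstract}

\section{Introduction}

In the {\em East process} each site of $\mathbb Z$ is empty or is occupied by a particle. A site whose left neighbor is occupied is refreshed at rate $1$, becoming occupied with probability $p$ and empty otherwise. The other sites are frozen. The product Bernoulli($p$) measure $\mu$ is reversible, and the {\em relaxation time} is
\[
\tau(p)=\sup_f\frac{\var f}{\EE(f)},\qquad \EE(f)=\sum_i\mu(x_{i-1}\var_if).
\]
Here $x_i\in\{0,1\}$ is the state of site $i$, $\var_i$ is variance in that coordinate, and $f$ ranges over non-constant functions of finitely many sites. Write $\tau_N(p)$ for the same quantity on sites $\{1,\ldots,N\}$, with site $0$ permanently occupied. Throughout, $\log$ is the natural logarithm and
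\[ \theta=\log_2(1/p). \]

The model is due to J\"ackle and Eisinger \cite{JE}. Sollich and Evans \cite{SE} predicted $\log_2\tau(p)\sim\theta^2$ as $p\downarrow0$, and Aldous and Diaconis \cite[Theorem 1]{AD} proved
\begin{equation}\label{AD}
(\tfrac12-o(1))\theta^2\le\log_2\tau(p)\le(1+o(1))\theta^2 .
\end{equation}
Cancrini, Martinelli, Roberto and Toninelli \cite{CMRT} showed that $\frac12$ is the correct constant. The sharpest published estimate we know of is
\[ \log_2\tau(p)=\tfrac12\theta^2+\theta\log_2\theta+O(\theta). \]
It is due to Chleboun, Faggionato and Martinelli \cite[Theorem 2]{CFM1}, together with a lemma of Blondel; see \cite[section 2.4]{CFM2}. It leaves undetermined a factor $p^{O(1)}$. Our purpose is to obtain an asymptotic formula for $\tau(p)$ itself.

\begin{Theorem}\label{T1}
There exist $\delta>0$ and continuous functions $\Phi,\Psi:\mathbb R\to(0,\infty)$ of period $1$ such that the following hold as $p\downarrow0$.

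(a)
\[
\tau(p)=\bigl(1+O(\theta^{-\delta})\bigr)\,\Phi(\theta+\log_2\theta)\,\Psi(\log_2\theta)\;
2^{\theta^2/2}\left(\frac{2\sqrt2\,\theta}{\pi e}\right)^{\theta}\theta^{\frac12+\frac{\pi^2}8}.
\]

(b) For each fixed $K>0$ the same formula holds for $\tau_{\lceil K/p\rceil}(p)$, with $\Phi$ replaced by another continuous positive function $\Phi_K$ of period $1$.
\end{Theorem}

The function $\Psi$ comes from the lattice scale, and is read off from an explicit numerical sequence (Lemma \ref{LM}). The function $\Phi$ comes from the scale $1/p$, and is obtained as a limit.

Section \ref{sec-heur} explains why the rate of removing a particle across a gap should obey a certain recursion, and section \ref{sec-rec} analyzes that recursion. Its solutions define long-range Dirichlet forms on configurations without short gaps. Section \ref{sec-comp} bounds such a form by the East form. Section \ref{sec-ext} goes the other way, extending a test function from these configurations to all configurations. Section \ref{sec-pf} combines the two to compare the East process at two different values of $p$, and the theorem follows from Cauchy's criterion.

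\subsection{Remarks on related work and techniques}

{\bf 1.} Comparison with a long-range process is the method of \cite{AD} for the upper bound in (\ref{AD}), following Holley \cite{H}. Halving an interval at a variable point is the bisection method of \cite{CMRT}, and recursively built flows are used in \cite{CFM1,CFM2}. An argument of this type has about $\theta$ stages, so a constant factor lost per stage costs a power of $p$. We need the total loss to be $1+o(1)$.

{\bf 2.} Our test functions are defined by randomly deleting particles. This descends from the coalescing random jumps process of \cite{AD} and from the deterministic deletion algorithm of \cite{CFM1}. Here the deletion probabilities are chosen so as to give equality in the Cauchy--Schwarz step of the opposite bound.

{\bf 3.} Lemma \ref{LM}(d) is a nonlinear analog of de Bruijn's formula \cite{dB} for the number of binary partitions, which has a periodic factor of the same kind.

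{\bf 4.} We have no closed form for $\Phi$ or $\Psi$, and we have not proved that either is non-constant. The exponent $\delta$ is not optimized. The only earlier estimate used in the proof is the upper bound in (\ref{AD}).

\section{Heuristics}\label{sec-heur}

This section is motivation only. Let $\lambda(L)$ be the rate at which a particle at $0$ removes a particle at $L\ll1/p$ across an empty interval. By reversibility it creates a particle at $d$ at rate about $p\lambda(d)$. The new particle removes the one at $L$, before being removed itself, with probability $\lambda(L-d)/(\lambda(d)+\lambda(L-d))$. This suggests
\[
\lambda(L)\approx p\sum_{d+d'=L}H(\lambda(d),\lambda(d')),\qquad H(a,b):=\frac{ab}{a+b}.
\]
Because $\int dz/\cosh z=\pi$, the right side turns $e^{-aL}$, for small $a$, into $\frac{\pi p}{2a}e^{-aL/2}$. So each doubling of length halves the decay rate $a$. The decay rates that matter turn out to be $\theta2^{-n}$. They meet the lattice scale $a=1$ when $n\approx\log_2\theta$, and the equilibrium scale $a=p$ when $n\approx\theta+\log_2\theta$. Since $n$ is an integer, the fractional parts of these two numbers enter the answer. The exponent $\pi^2/8$ is half the variance of the density $1/(\pi\cosh z)$. It appears because $\log\lambda$ is slightly curved.

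\section{The recursion for removal rates}\label{sec-rec}

We write $c,C$ for positive absolute constants which may change from line to line, and $\asymp$ for equality up to such constants. The function $H$ is increasing and homogeneous, and $\frac12\min(a,b)\le H(a,b)\le\min(a,b)$. With $\alpha=b/(a+b)$,
\begin{equation}\label{H1}
\frac{H(av,bv')}{H(a,b)}=\frac1{\alpha/v+(1-\alpha)/v'}\le\alpha v+(1-\alpha)v' .
\end{equation}

\subsection{A sequence not involving $p$}

Define positive numbers $M(y)$ by $M(0)=1$ and
\begin{equation}\label{Mdef}
M(y)=2\sum_{i+j=y,\ i,j\ge0}H(M(i),M(j)).
\end{equation}
For $y\ge1$ this says $M(y)=4M(y)/(1+M(y))+\Sigma_y$, where $\Sigma_y\ge0$ involves only earlier terms. There is a unique positive root, and $M$ is strictly increasing by induction. For instance $M(1)=3$ and $M(2)=3+2\sqrt3$. Extend $M$ to $[0,\infty)$ by linear interpolation. Define a transition matrix
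\[
Q(y,i)=\frac{4H(M(i),M(j))}{M(y)}\cdot\frac{M(j)}{M(i)+M(j)},\qquad 0\le i\le y,\quad j=y-i.
\]
By (\ref{H1}) and Jensen's inequality, every positive sequence $v$ satisfies
\begin{equation}\label{Qv}
\frac{M(y)}{Q(1/v)(y)}\le2\sum_{i+j=y}H(M(i)v(i),M(j)v(j))\le M(y)\,Qv(y).
\end{equation}
For $y\ge2$ let $m=m(y)$ solve $m2^m=y$, and put
\[ \tilde M(y)=2^{m(m-1)/2}(\pi e)^m\,m^{1/2-\pi^2/8}. \]
Put $\tilde M(y)=1$ for $y<2$.

\begin{Lemma}\label{LM}
In (a), (b) and (d) let $y$ be large, $m=m(y)$ and $\xi=m(2i/y-1)$.

(a) $M(y)\asymp\tilde M(y)\asymp(y/m)\tilde M(y/2)$, and $Q(y,i)\le C(m/y)e^{-c|\xi|}$.

(b) $yM'(y)/M(y)=m+O(\log m)$.

(c) There is $c_0\in(0,\frac12)$ such that $\sum_iiQ(y,i)\le\frac y2(1-2c_0/n)$ whenever $1\le y<2^n$.

(d) There is a continuous positive $\Psi$ of period $1$ with $M(y)=(1+O(m^{-1/3}))\tilde M(y)/\Psi(-m)$.
\end{Lemma}

{\em Proof.} (a) Let $\beta=\log_2\pi-\frac12$. Differentiation gives
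\begin{equation}\label{Bdef}
\frac{dm}{d\log_2y}=1-\frac1{m\log2}+O(m^{-2}),\qquad
B:=\frac{y\tilde M'}{\tilde M}=m+\beta+\frac{\frac12-\frac{\pi^2}8-\beta}{m\log2}+O(m^{-2}).
\end{equation}
In the next three displays evaluate $m$ and $B$ at $x=y/2$. Integrating (\ref{Bdef}),
\[
\tilde M(y)/\tilde M(x)=\pi2^m\bigl(1-(\beta+\pi^2/8)/m+O(m^{-2})\bigr).
\]
For $|z|\le\log^2m$,
\[
\log\tilde M(x(1\pm z/B))=\log\tilde M(x)\pm z-z^2/(2B)+O((z^2+|z|^3)/m^2),
\]
while $\tilde M(\min(i,y-i))\le Ce^{-c|\xi|}\tilde M(x)$ for every $i$. Since $\int dz/\cosh z=\pi$ and $\int z^2dz/\cosh z=\pi^3/4$,
\begin{equation}\label{approx}
2\sum_{i+j=y}H(\tilde M(i),\tilde M(j))=\frac{\pi x}B\tilde M(x)\Bigl(1-\frac{\pi^2}{8B}+O(m^{-2})\Bigr)=\tilde M(y)(1+O(m^{-2})).
\end{equation}
Let $u=M/\tilde M$. In (\ref{Mdef}) each term with $\min(i,j)\le0.45y$ lies between $0$ and $M(\min(i,j))$. Comparing the other terms with (\ref{approx}),
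\[
(1-Cm^{-2})\min_{i\le0.55y}u(i)\le u(y)\le(1+Cm^{-2})\max_{i\le0.55y}u(i).
\]
The errors are summable over geometric scales, so $u\asymp1$. The bound on $Q$ follows from $Q(y,i)\le4M(\min(i,y-i))/M(y)$.

(b) Put $b_y=(y+1)(M(y+1)/M(y)-1)$. By symmetry,
\begin{align*}
(y+1)M(y+1)&=4\sum_{i+j=y}(i+1)H(M(i+1),M(j)),\\
(y+2)M(y)&=4\sum_{i+j=y}(i+1)H(M(i),M(j)).
\end{align*}
Subtract, and use (\ref{H1}) with $\alpha=M(j)/(M(i)+M(j))$:
\[
b_y=1+\sum_iQ(y,i)\frac{b_i}{1+(1-\alpha)b_i/(i+1)} .
\]
By (a), $Q(y,\cdot)$ gives mass $1-O(y^{-c})$ to $I_y=[0.45y,0.55y]$. Hence $\max_{i\le y}b_i\le2+\max_{i\le0.55y}b_i$ for large $y$, and so $b_y=O(\log y)$. The identity now reads $b_y=1+\sum_{i\in I_y}Q(y,i)b_i+O(y^{-c})$. Also $\sum_{i\in I_y}Q(y,i)|\log_2(2i/y)|=O(1/m)$ by (a). Therefore
\[ |b_y-\log_2y|\le\max_{i\in I_y}|b_i-\log_2i|+O(1/m). \]
Summing over scales gives $b_y=\log_2y+O(\log m)$, which is (b).

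(c) By (b), on $|\xi|\le\log^2m$ the weight $Q(y,i)$ is proportional to
\[ e^{-\xi}\cosh^{-2}\xi\,\bigl(1+O((1+\xi^2)m^{-1}\log m)\bigr). \]
The probability density $e^{-\xi}/(\pi\cosh^2\xi)$ has mean $-1$. So by (a), under $Q(y,\cdot)$,
\begin{equation}\label{drift}
E\xi=-1+O(m^{-1}\log m),\qquad E\xi^2=O(1).
\end{equation}
This proves (c) for large $y$. For each of the remaining $y\ge1$ the mean of $i$ is strictly less than $y/2$, because $M$ is strictly increasing.

(d) Taking $v=1/u$ in (\ref{Qv}) and using (\ref{approx}),
\begin{equation}\label{subh}
u(y)\le Qu(y)+O(m^{-2}),\qquad 1/u(y)\le Q(1/u)(y)+O(m^{-2}).
\end{equation}
Run a Markov chain $Y_0=\lfloor y\rfloor,Y_1,\ldots,Y_j$ with $j\le m/2$, whose step from $z$ has law $Q(z,\cdot)$ conditioned on $I_z$. Then $m(Y_i)\ge m/3$ throughout, and the conditioning does not affect (\ref{drift}) or (\ref{subh}). By (\ref{Bdef}), a step from $z$ changes $m(\cdot)$ by
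\[ -1+\frac{\xi+1}{m(z)\log2}+O((1+\xi^2)/m^2). \]
So the increments of $m(Y_i)+i$ have conditional mean $O(m^{-2}\log m)$ and second moment $O(m^{-2})$. Hence $E|m(Y_j)-(m-j)|=O(m^{-1/2})$.

The function $U(m)=u(m2^m)$ has derivative $O(\log m)$, by (b) and (\ref{Bdef}). Iterating (\ref{subh}) along the chain gives $U(m)\le U(m-j)+O(m^{-1/3})$, and the same for $1/U$. Summing over dyadic ranges, $U(m+j)$ converges as $j\to\infty$, locally uniformly in $m$, to a limit within $O(m^{-1/3})$ of $U(m)$. Call this limit $1/\Psi(-m)$. \qed

\subsection{Scales and an envelope}

From now on $p$ is small. Call a quantity {\em tiny} if it is $O(\exp(-\theta^c))$ and {\em moderate} if it is $O(\exp(\log^C\theta))$. The product of a tiny and a moderate quantity is tiny. Define $A=A(p)$ by
\[
1/A=\Psi(\log_2\theta)\,2^{\theta(\theta+3)/2}(\pi e)^{-\theta}\,\theta^{\theta+1/2+\pi^2/8}.
\]
Theorem \ref{T1}(a) then says that $A\tau$ is close to $\Phi(\theta+\log_2\theta)$. For integers $n\ge0$ put
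\begin{gather*}
s_n=\theta+\log_2\theta-n,\qquad a_n=\theta2^{-n}=p2^{s_n},\\
k_n(L)=(p/2)^nM(2^n-L)\,1_{(L\le2^n)},\qquad
\phi_n(L)=A\,2^{s_n(s_n+3)/2}\pi^{-s_n}e^{-a_nL}.
\end{gather*}
These satisfy
\begin{equation}\label{succ}
k_{n+1}(L)=p\sum_{d\in\mathbb Z}H(k_n(d),k_n(L-d)),\qquad \phi_{n+1}(L)=\frac{\pi p}{2a_n}\phi_n(L/2),
\end{equation}
where $H(0,0)=0$. Let $n_1=\lceil\log^{10}\theta\rceil$. Let $n_2$ be any integer for which $s_*:=s_{n_2}$ lies in $[\frac12\theta^{1/10},2\theta^{1/10}]$.

\begin{Lemma}\label{Lk}
Let $n_1\le n\le n_2$ and $0\le L\le2^n$. Put $\nu=n-\log_2\theta$ and $v=a_n(2^n-L)/\nu$, so that $a_nL=s_n-\nu(v-1)$.

(a) $k_n(L)\le\theta^C\exp(-c\nu\min(|v-1|,|v-1|^2))\,\phi_n(L)$.

(b) If $s_n$ and $a_nL$ are $O(\theta^{1/10})$ then $k_n(L)=(1+O(\theta^{-1/3}))\phi_n(L)$.

(c) $\phi_{n_1}(2^{n_1})$ and $p^{n_1}$ agree up to a moderate factor.
\end{Lemma}

{\em Proof.} Put $y=2^n-L=v\nu2^\nu$. The ratio $k_n/\phi_n$ is a constant multiple of $M(y)e^{-a_ny}$. Replace $M$ in it by $\tilde M/\Psi(\log_2\theta)$, which changes it by a bounded factor. At $v=1$ we have $m(y)=\nu$ and $a_nL=s_n=\theta-\nu$, and substitution shows that the new ratio is exactly $(\nu/\theta)^{1/2-\pi^2/8}$. Comparing with $y=0$ gives (c).

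The derivative of the logarithm of the new ratio with respect to $\log y$ is $m(y)-\nu v+O(1)$. This equals $\nu(1-v)+O(1)$ for $v\in[\frac12,2]$, and is at most $-\nu v/3$ for $v\ge2$. For $v\le\frac12$ it is positive unless $y=O(1)$, because $\nu v=m2^{m-\nu}$. This gives (a). In (b) both $v$ and $\nu/\theta$ are $1+O(\theta^{-9/10})$. By Lemma \ref{LM}(b,d) the replacement then costs only a factor $1+O(\theta^{-1/3})$. \qed

\medskip
The graphs of $\phi_n$ and $\phi_{n+1}$ cross at
\[ \kappa_n=2(s_n\log2-\log(\pi/2))/a_n, \]
and $\phi_{n+1}(L)/\phi_n(L)=\exp(a_n(L-\kappa_n)/2)$. For $n<n_2$ we have $\kappa_{n+1}/\kappa_n=2+o(1)$. Fix the three lengths
\[ r_*=\kappa_{n_2-1},\qquad r_2=r_*/100,\qquad r_1=2^{-s_*}r_*. \]
Note that $pr_*\asymp s_*2^{-s_*}$ is tiny. Error terms will be measured against the {\em envelope}
\[
\rho(L)=\begin{cases}p^n\exp(\sqrt\theta\,(1-L2^{-n})),\ \ n=\lceil\log_2L\rceil,& 1\le L\le2^{n_1-1},\\
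\max_{n_1\le n\le n_2}\phi_n(L),&L>2^{n_1-1}.\end{cases}
\]
If the maximum is attained at $n$ then $a_nL\ge s_n/2$, and also $a_nL\le3s_n$ when $L\le3r_*$.

\begin{Lemma}\label{Lrho}
The function $\rho$ is decreasing. There is a tiny $\eta$ such that, for real $d\ge1$ and $d^\circ=\min(d,r_*)$,

(a) $\rho(1.03d)\le\eta\rho(d)$;

(b) $\sum_{L\ge d}\rho(L)\le Cd^\circ\rho(d)$;

(c) $pd^\circ\rho(d)\le\eta\rho(d+0.96d^\circ)$;

(d) $\rho(d)\le pr_*\rho(4d/7)$ if $d\ge3r_*$.
\end{Lemma}

{\em Proof.} All jumps of $\rho$ are downward. At $2^{n_1-1}$ this follows from Lemma \ref{Lk}(c) and $e^{\theta/2}=p^{-0.72\ldots}$. Between jumps $-L\rho'/\rho\ge c\theta^{1/10}$. This gives (a), and hence (b) for $d\le r_*$. On $[r_*,\infty)$ we have $\rho=\phi_{n_2}$, and $\exp(a_{n_2}r_*)\asymp2^{s_*}$. This gives (d), and also (b) and (c) for $d\ge r_*$.

It remains to bound $pd\rho(d)/\rho(1.96d)$ for $d<r_*$. If $\rho(d)=\phi_n(d)$, use $\rho\ge\phi_{n+1}$ and (\ref{succ}) to get the bound $a_nd\exp(-0.02a_nd)$, which is tiny. Now let $d\le2^{n_1-1}$ and $n=\lceil\log_2d\rceil$. If $1.96d\le2^n$ the ratio is at most $pde^{\sqrt\theta}$. Otherwise it is at most a moderate multiple of $d\exp(-0.01\sqrt\theta)$, where we use Lemma \ref{Lk}(c) if $n=n_1-1$. Both bounds are tiny. \qed

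\subsection{Upper and lower solutions}

Call an ordered pair of positive integers $(d,d')$ with sum $L$ a {\em split} of $L$ if $\max(d,d')\le1.1\min(d,d')$. Both parts then lie in $[L/2.1,L/1.9)$. Define the monotone homogeneous operator
\[ T\lambda(L)=p\sum_{{\rm splits}\ (d,d')\ {\rm of}\ L}H(\lambda(d),\lambda(d')). \]
Write $\bigoplus_jz_j=(\sum_jz_j^\sigma)^{1/\sigma}$, where $\sigma$ is the small absolute constant of Lemma \ref{Lplus} below. Put $\bar\rho=\bigoplus_{n_1\le n\le n_2}\phi_n$. The following proposition is the goal of this section.

\begin{Proposition}\label{Prates}
There are absolute constants $\delta>0$ and $L_0$, and positive functions $\lambda^+,\lambda^-$ on $\{1,2,\ldots\}$, with the following properties.

(i) $\lambda^+(1)\ge1$ and $T\lambda^+\le\lambda^+$. On $[1,r_*/2]$ both $\lambda^+/\rho$ and $\rho/\lambda^+$ are moderate.

(ii) $\lambda^-(1)=1$. For each $L\ge2$, either $\lambda^-(L)\le T\lambda^-(L)$, or $L\le L_0$ and $\lambda^-(L)\le C\theta^{-\delta}p^{\lceil\log_2L\rceil}$. Also $\lambda^-\ge\rho/2$ on $[r_2,3r_*]$.

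(iii) $\lambda^+=(1+O(\theta^{-\delta}))\bar\rho$ on $[r_1/3,3r_1]$.

(iv) $\lambda^+\le(1+O(\theta^{-\delta}))\lambda^-$ on $[r_2/3,2r_2]$.
\end{Proposition}

A maximum of lower solutions is again a lower solution. For upper solutions the corners of a maximum must be rounded, which is the role of $\bigoplus$.

\begin{Lemma}\label{Lplus}
There is $\sigma\in(0,1)$ with the following property. Let $0<b\le\theta^{-10}$. Write $T^\circ\chi=\sum_uH(\chi(u),\chi(-u))$, where $u$ ranges over the points of $\mathbb Z$ (or of $\mathbb Z+\frac12$) with $|u|\le100b^{-1}\log\theta$. Take at most six functions
\[ \chi_j(u)=t_j^{1/\sigma}\exp(-b_ju+\omega_j(u)), \]
where $t_j\ge0$, $\sum t_j=1$, $b_j\in[b/3,3b]$ and $|\omega_j|\le w\le1$. Then
\[ T^\circ\Bigl(\bigoplus_j\chi_j\Bigr)\le\bigl(1+C(1-t_1)w+C\theta^{-5}\bigr)\bigoplus_jT^\circ\chi_j. \]
\end{Lemma}

{\em Proof.} First suppose all $\omega_j=0$. At the cost of factors $1+O(\theta^{-5})$ we may replace the sums by integrals over $\mathbb R$, and then scale to $b=1$. Let $\bar b$ and $V$ be the mean and variance of the $b_j$ under the weights $t_j$, and let $\chi=\bigoplus\chi_j$. By Taylor's theorem,
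\[ \log\chi(u)+\bar bu\le z(u):=\sigma Vu^2e^{3\sigma|u|}. \]
So the integrand $h(u)=H(\chi(u),\chi(-u))$ satisfies $(1-z(u))h(u)\le1/(2\cosh\bar bu)$. Also $h(u)\le e^{-|u|/3}$. For $\sigma\le1/20$ it follows that $\int h\le\frac\pi{2\bar b}(1+C\sigma V)$, with $C$ independent of $\sigma$. On the other side,
\[
\frac\pi2\Bigl(\sum t_jb_j^{-\sigma}\Bigr)^{1/\sigma}\ge\frac\pi2\prod b_j^{-t_j}\ge\frac\pi{2\bar b}e^{V/18}.
\]
Fixing $\sigma$ small enough settles this case.

In general, replace $\omega_j$ by $x\omega_j$ with $0\le x\le1$, and let $F(t,x)$ be the logarithm of the ratio of $T^\circ(\bigoplus\chi_j)$ to $\bigoplus T^\circ\chi_j$. We have shown $F(t,0)\le C\theta^{-5}$. Also $F(t,x)=0$ when $t_1=1$. So it suffices to show $|\partial_x\partial_{t_j}F|\le Cw$.

In the numerator, the summand at $u$ is $O(e^{-b|u|/3})$ and the sum is at least $c/b$. The derivatives $\partial_x$, $\partial_{t_j}$ and $\partial_x\partial_{t_j}$ multiply that summand by $O(w)$, $O(e^{3\sigma b|u|})$ and $O(we^{3\sigma b|u|})$ respectively. This gives the required bound for the numerator. The denominator has the form $(\sum t_jR_j(x)^\sigma)^{1/\sigma}$ with $R_j\asymp1/b$ and $|\partial_x\log R_j|\le w$, which gives the same bound. \qed

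\medskip
{\em Proof of Proposition \ref{Prates}.}

{\bf Step 1: a lower solution.} With $c_0$ from Lemma \ref{LM}(c), put $\Lambda_n=\theta^{c_0/2}(n+1)^{-c_0}$ and $u_n(y)=1+\Lambda_ny2^{-n}$. For $L\le3r_*$ define
\[ \underline\lambda(L)=\max_{\log_2L\le n\le n_2}k_n(L)/u_n(2^n-L). \]
By Lemma \ref{Lk}(b),
\begin{equation}\label{lowtop}
\underline\lambda\ge(1-O(\theta^{-c_0/2}))\rho\quad\mbox{on }[r_1,3r_*].
\end{equation}
We check that $\underline\lambda$ satisfies (ii) on $[1,3r_*]$. For $L\le L_0$ and small $p$ the maximum is attained at $n=\lceil\log_2L\rceil$, because $k_n(0)$ decreases in $n\le n_2$ by Lemma \ref{LM}(a). So $\underline\lambda(1)=1$, the powers of $2$ satisfy the first alternative in (ii), and the other $L\le L_0$ satisfy the second.

Now let $L>L_0$, let $n$ attain the maximum, and put $y=2^n-L$. The pair $(2^{n-1}-i,2^{n-1}-j)$ with $i+j=y$ is a split exactly when $|2i-y|\le L/21$. Let $q$ be the $Q(y,\cdot)$-probability that this fails. By (\ref{H1}) and Cauchy--Schwarz,
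\[ T\underline\lambda(L)\ge k_n(L)(1-q)^2/Qu_{n-1}(y). \]
By Lemma \ref{LM}(c), $Qu_{n-1}(y)\le1+(1-c_0/n)\Lambda_ny2^{-n}$. This suffices when $q=0$. If $q>0$ then $y>2^n/22$, so $Qu_{n-1}(y)\le(1-cn^{-2})u_n(y)$. Moreover $q\le C\exp(-cnL2^{-n})$ by Lemma \ref{LM}(a). If $L\ge2^n/10$ this is at most $Ce^{-cn}$. If $L<2^n/10$, then maximality of $n$ and Lemma \ref{LM}(a,b) give
\[
2\theta^{c_0/2}\ge\frac{k_{n-1}(L)}{k_n(L)}\ge\frac c{p2^n}\exp(-CnL2^{-n}).
\]
Since $p2^n$ is tiny, so is $q$. In both cases $T\underline\lambda(L)\ge\underline\lambda(L)$, provided $L_0$ is large enough.

{\bf Step 2: an upper solution.} Put
\[ \hat\lambda(L)=k_n(L)\exp(\sqrt\theta(1-L2^{-n})),\qquad n=\lceil\log_2L\rceil, \]
and $h_n=\exp(-\log^5\theta+\log^3\theta\,\log n)$. Define $\bar\lambda=\hat\lambda$ on $[1,2^{n_1-1}]$, and beyond that
\begin{equation}\label{bar}
\bar\lambda=\bigoplus_{n_1\le n\le n_2}(k_n\oplus h_n\phi_n).
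\end{equation}
By Lemma \ref{Lk}, $\bar\lambda$ and $\rho$ agree up to moderate factors, and
\begin{equation}\label{uptop}
\bar\lambda=(1+O(\theta^{-1/4}))\bar\rho\quad\mbox{on }[r_1/3,r_*].
\end{equation}
In particular
\begin{equation}\label{08}
\bar\lambda(d)\le p^{n-0.8}\quad\mbox{for }d>2^{n-1},\ n\le n_1.
\end{equation}
We bound $T\bar\lambda(L)/\bar\lambda(L)$ in three ranges.

{\em Range $2\le L\le2^{n_1}$.} Let $n=\lceil\log_2L\rceil$ and $b=\sqrt\theta\,2^{1-n}$. By (\ref{08}), splits with a part exceeding $2^{n-1}$ contribute a tiny multiple of $\hat\lambda(L)$. We claim that the other splits contribute at most $\hat\lambda(L)$. Write their parts as $L/2\pm u$ with $u\ge0$, and take out the common factor $\exp(\sqrt\theta(1-L2^{-n}))$.

If $L>2.1\cdot2^{n-2}$, both parts exceed $2^{n-2}$. The claim then follows from (\ref{succ}), because $H(ae^{bu},a'e^{-bu})\le H(a,a')$ for $a\ge a'$. Otherwise, bound each term with $u>0$ by $e^{-bu}k_{n-1}(L/2+u)$. If $b\ge2$ this is at most the corresponding term of (\ref{succ}). If $b<2$ the total contribution is at most $Cpb^{-1}k_{n-1}(L/2)$. By Lemma \ref{LM}(a) this is at most $Cn\theta^{-1/2}k_n(L)$. The claim follows.

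When $n=n_1$ we must also compare $\hat\lambda(L)$ with (\ref{bar}). If $1-L2^{-n}\le\theta^{-3/4}$ then $\hat\lambda(L)\le(1+O(\theta^{-1/4}))k_n(L)$. Otherwise $\nu v>\theta^{1/4}$ in Lemma \ref{Lk}(a), which gives $\hat\lambda(L)\le h_n\phi_n(L)$.

{\em Range $2^{n_1}<L\le1.05\cdot2^{n_1}$.} Here $T\bar\lambda(L)\le Lp^{n_1+0.2}$ by (\ref{08}). By Lemma \ref{Lk}(c), $\bar\lambda(L)\ge p^{n_1+0.1}$, which is larger.

{\em Range $1.05\cdot2^{n_1}<L\le r_*/2$.} Only formula (\ref{bar}) is involved. Let $\rho(L/2)=\phi_n(L/2)$, so that $n\le n_2-2$, and put $b=a_n$. Consider the arguments $L/2+u$ with $|u|\le100b^{-1}\log\theta$. For $|j-n|\le1$, call the term $h_j\phi_j$ of (\ref{bar}) {\em active}. For the same $j$, call $k_j$ active if its parameters in Lemma \ref{Lk} satisfy $|v-1|\le\nu^{-1/2}\log^3\theta$ at $L/2$.

By Lemma \ref{Lk}(a), dropping all inactive terms changes $\bar\lambda$ at these arguments by a factor $1+O(\theta^{-5})$. By Lemma \ref{LM}(b), the active terms have, up to a common factor, the form required in Lemma \ref{Lplus}, with $w=Cn^{-1}\log^2\theta$. Splits with larger $|u|$ contribute a fraction $O(\theta^{-5})$, because (\ref{bar}) is decreasing and $bL\le C\theta$.

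By (\ref{succ}), $pT^\circ k_j\le k_{j+1}(L)$ and $pT^\circ\phi_j\le(1+Cb)\phi_{j+1}(L)$. So Lemma \ref{Lplus} gives
\[ T\bar\lambda(L)\le(1+Cw+C\theta^{-5})\bar\lambda(L). \]
When $s_n\ge\theta^{2/3}$ the term $Cw$ can be removed. Indeed an active $k_j$ then has $a_jL/2=(1+o(1))s_j$, so there is at most one. Number the active terms so that all but the first are of the form $h_j\phi_j$. These make up a fraction at least $c(1-t_1)$ of $\sum_j(T^\circ\chi_j)^\sigma$. Since $h_{j+1}/h_j\ge1+cn^{-1}\log^3\theta$, we gain a factor $1-c(1-t_1)n^{-1}\log^3\theta$. This outweighs the loss $C(1-t_1)w$ in Lemma \ref{Lplus}.

Let $\delta_j$ be the maximum of $(T\bar\lambda/\bar\lambda-1)^+$ on $[1.9^j,1.9^{j+1})\cap[1,r_*/2]$. We have shown that $\delta_j=O(\theta^{-1/4})$ for $O(1)$ values of $j$, that $\delta_j=O(\theta^{-1}\log^2\theta)$ for $O(\theta^{2/3})$ values, and that $\delta_j=O(\theta^{-5})$ for the remaining $O(\theta)$ values. So $\sum\delta_j=O(\theta^{-1/4})$. Multiply $\bar\lambda$ on the $j$'th interval by $\prod_{i\le j}(1+\delta_i)$. Then $T\bar\lambda\le\bar\lambda$ on $[1,r_*/2]$, and (\ref{uptop}) still holds.

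{\bf Step 3: closing the difference.} On $[1,3r_1]$ let $\lambda^+=\bar\lambda$ and $\lambda^-=\underline\lambda$. For larger $L$ define $\lambda^\pm(L)=T\lambda^\pm(L)$ recursively. By monotonicity,
\[ \underline\lambda\le\lambda^-\le\lambda^+\le\bar\lambda\quad\mbox{on }[r_1,r_*/2], \]
and $\underline\lambda\le\lambda^-$ up to $3r_*$. This proves (i)--(iii).

By (\ref{lowtop}) and (\ref{uptop}), $\lambda^\pm\asymp\rho$ on $[r_1,r_*/2]$. Given $W\ge1$, call a point $d$ of this interval {\em regular} if $a_n|d-\kappa_n|\ge W$ for all $n<n_2$. At regular points $\lambda^+/\lambda^-\le1+\Delta$, where $\Delta=C(e^{-\sigma W/2}+\theta^{-c})$.

Let $L\in(3r_1,r_*/2]$ and let $b$ be the decay rate of $\rho$ at $L/2$. Then $T\lambda^-(L)\le Cp\rho(L/2)/b$, and the split $L/2\pm u$ contributes at least $cp\rho(L/2)e^{-Cb|u|}$. When $W=O(\log\theta)$, at most one $\kappa_n$ lies within $O(W/b)$ of $L/2$. So there is an interval of $u$'s of length $1/b$, with $b|u|\le CW$, on which both parts are regular. These splits supply a fraction at least $q=ce^{-CW}$ of $T\lambda^-(L)$.

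Let $V_j$ be the maximum of $\lambda^+/\lambda^-$ on $[3\cdot2.1^jr_1,r_*/2]$. Then $V_0\le C$ and
\[ V_{j+1}-1-\Delta\le(1-q)(V_j-1-\Delta)^+. \]
Take $W$ to be a small enough multiple of $\log\theta$ that $q\ge\theta^{-1/20}$. There are at least $c\theta^{1/10}$ steps before $r_2/3$ is reached, and (iv) follows. \qed

\section{The comparison argument}\label{sec-comp}

\subsection{The long-range forms}

Work on sites $\{1,\ldots,N\}$ and identify a configuration with its set $S$ of particles. The {\em gaps} of $S$ are those between consecutive points of $S\cup\{0\}$. An {\em edge} is a pair $\be=(S,x)$ with $x\in S$. Its {\em length} $|\be|$ is the length of the gap ending at $x$. Put
\[ \nabla_\be f=f(S)-f(S\setminus x),\qquad D(\be)=\mu(S)(\nabla_\be f)^2. \]
Then $\EE(f)=(1-p)\sum_{|\be|=1}D(\be)$. Adding a particle multiplies $\mu(S)$ by $\epsilon:=p/(1-p)$.

For real $r\ge1$ let $\Omega_r$ be the set of configurations all of whose gaps are at least $r$. It is closed under deleting particles. For a function $k\ge0$ put
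\[ \EE_r[k](f)=\sum_{\be=(S,x):\ S\in\Omega_r}k(|\be|)D(\be). \]
Put $\lambda^\pm_r(1)=1$. For $L\ge2$ let $\lambda^\pm_r(L)$ be the part of $T\lambda^\pm(L)$ coming from splits whose smaller part is less than $r$. Thus $\lambda^+_r\le\lambda^+$, and $\lambda^\pm_r$ vanishes beyond $2.1r$. Also $\EE=(1-p)\EE_1[\lambda_1^+]$.

\begin{Proposition}\label{Pcomp}
For every tiny $\zeta$, uniformly in $N$ and $f$,
\[ \EE_{r_2}[\lambda^+_{r_2}+\zeta\rho](f)\le(1+O(\theta^{-\delta}))\,\EE(f). \]
\end{Proposition}

The proof rests on one identity. Given $\be=(S,x)$ and a site $y$ inside its gap, put
\[ \be_1=(S\cup y,\,y),\qquad\be_2=(S\cup y,\,x),\qquad\be_3=((S\cup y)\setminus x,\,y). \]
The four edges form a square, so
\begin{equation}\label{square}
\nabla_\be f=\nabla_{\be_2}f-\nabla_{\be_1}f+\nabla_{\be_3}f .
\end{equation}

\subsection{Clean edges}

Call $\be$ {\em clean} if $|\be|\le3r_*$ and each gap adjacent to its own gap is longer than $\frac34|\be|$. If $\be$ is clean and $y$ divides its gap according to a split, then $\be_1,\be_2,\be_3$ are clean. We call $\be_1$ and $\be_2$ {\em children} of $\be$.

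An edge has at most one parent. Indeed a parent is obtained by merging the gap of the edge, of length $d$ say, with an adjacent gap of length in $[d/1.1,1.1d]$. If both adjacent gaps had such lengths, neither merger would be clean. So the clean edges form a forest. Put $I(\be)=\lambda^-(|\be|)D(\be)$, and let $X$ be the sum of $I$ over all clean edges.

\begin{Lemma}\label{Lclean}
The sum of $I$ over any antichain of this forest is at most $(1+O(\theta^{-\delta}))\EE(f)$. Also $X\le C\theta\,\EE(f)$.
\end{Lemma}

{\em Proof.} Let $z=\sqrt{pr_*}$, which is tiny. Cauchy--Schwarz gives $H(a,b)(u+v)^2\le au^2+bv^2$. So for each split $(d,d')$ of $|\be|$, (\ref{square}) implies
\begin{equation}\label{onesplit}
pH(\lambda^-(d),\lambda^-(d'))D(\be)\le(1+z)(I(\be_1)+I(\be_2))+2pz^{-1}I(\be_3).
\end{equation}
When $\lambda^-\le T\lambda^-$ at $|\be|$, summing over splits bounds $I(\be)$. Start from an antichain and apply this repeatedly, stopping at length $1$ and at the exceptional lengths in Proposition \ref{Prates}(ii). There are $O(\theta)$ generations, and no edge is reached twice. A given edge serves as $\be_3$ at most $3r_*$ times, once for each possible $x$. So the last terms in (\ref{onesplit}) total at most $CzX$.

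Let $D_L$ be the sum of $D$ over all edges of length $L$. Using (\ref{square}) at the midpoint gives $D_L\le Cp^{-1}(D_{\lfloor L/2\rfloor}+D_{\lceil L/2\rceil})$. Hence $p^{\lceil\log_2L\rceil}D_L\le CD_1$ for $L\le L_0$, and the exceptional lengths contribute $O(\theta^{-\delta})\EE(f)$.

So the maximum $\Sigma$ over antichains satisfies $\Sigma\le(1+O(\theta^{-\delta}))\EE(f)+CzX$. The clean edges with lengths in $[1.9^j,1.9^{j+1})$ form an antichain, so $X\le C\theta\Sigma$. Both assertions follow. \qed

\subsection{The remaining edges}

\begin{Lemma}\label{Ldirty}
The edges which are not clean contribute a tiny fraction of $\EE_{r_2}[\rho](f)$. Consequently $\EE_{r_2}[\rho](f)\le C\theta\,\EE(f)$.
\end{Lemma}

{\em Proof.} Put $w(L)=pr_*\rho(4L/7)$. We first show that $\EE_{r_2}[w](f)$ is a tiny multiple of $\EE_{r_2}[\rho](f)$. For $r_2\le L\le r_*$ we have $w(L)\le C\eta\rho(L)$ by Lemma \ref{Lrho}(c).

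For an edge of length $L>r_*$, average (\ref{square}) over the $y$ in the middle tenth of its gap. The new edges lie in $\Omega_{r_2}$. Their lengths $d$ satisfy $1.03d\le4L/7$, so $w(L)\le pr_*\eta\rho(d)$. An edge arises at most twice as $\be_1$ or $\be_2$, each time with coefficient $Cw(L)/(\epsilon L)$. It arises $O(d)$ times as $\be_3$, each time with coefficient $Cw(L)/L$. Its total coefficient is therefore $O(\eta\rho(d))$, as required.

By Lemma \ref{Lrho}(d), this disposes of the edges longer than $3r_*$. Any other edge which is not clean, of length $L$ say, has an adjacent gap of length $d\le\frac34L$. Merge the two gaps to form an edge $\be$, so that the given edge is $\be_1$ or $\be_2$. Use (\ref{square}) to express its gradient through the other three. We bound the coefficients that these three receive.
\begin{itemize}
\item The other one of $\be_1,\be_2$ has length $d$. It arises at most twice, with coefficient $3\rho(L)\le3\eta\rho(d)$.
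\item The edge $\be_3$ has length at most $L$ and has one particle fewer. Summing over the position of that particle gives coefficient at most $Cpr_*\rho(|\be_3|)$.
\item The edge $\be$ has length at most $7L/4$ and also has one particle fewer. Its coefficient is at most $Cw(|\be|)$.
\end{itemize}
This proves the first assertion. The second follows from Lemma \ref{Lclean}, since $\rho\le2\lambda^-$ on $[r_2,3r_*]$. \qed

\medskip
{\em Proof of Proposition \ref{Pcomp}.} The function $\lambda^+_{r_2}$ is at most a moderate multiple of $\rho$. So by Lemma \ref{Ldirty}, the term $\zeta\rho$ and the edges which are not clean contribute a tiny multiple of $\EE(f)$. On the clean edges, Proposition \ref{Prates}(iv) lets us replace $\lambda^+_{r_2}$ by $\lambda^-_{r_2}$. Apply (\ref{onesplit}) to each split occurring in $\lambda^-_{r_2}$. The terms with $\be_3$ total at most $CzX$.

The children so obtained lie outside $\Omega_{r_2}$, and so do all their descendants. Their parents lie in $\Omega_{r_2}$. Hence these children form an antichain, and Lemma \ref{Lclean} applies. \qed

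\section{The extension argument}\label{sec-ext}

\subsection{Overview}

Fix a positive integer $\ell\le\theta^5$. A superscript $\ell$ on $\Omega_r$ or $\EE_r$ means restriction to configurations with at most $\ell$ particles. Call a function {\em pinned} if it vanishes whenever $N\notin S$.

\begin{Proposition}\label{Pext}
Let $1\le r\le r'\le r_*/10$. Every function $f$ on $\Omega^\ell_{r'}$ has an extension $g$ to $\Omega^\ell_r$, with $\|g\|_\infty=\|f\|_\infty$ and pinned if $f$ is, such that the following holds. For each tiny $\zeta\ge0$ there is a tiny $\zeta'$, not depending on $r,r',N,f$, with
\[ \EE^\ell_r[\lambda^+_r+\zeta\rho](g)\le(1+\zeta')\,\EE^\ell_{r'}[\lambda^+_{r'}+\zeta'\rho](f). \]
\end{Proposition}

Let $B$ be a moderate bound for $\lambda^+/\rho$ and $\rho/\lambda^+$ on $[1,r_*/2]$. It suffices to treat $r'\le1.05r$, and to find a tiny $\eta_1$ such that for all $\zeta\le1$
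\begin{equation}\label{step}
\EE^\ell_r[\lambda^+_r+\zeta\rho](g)\le(1+\eta_1)(1+B\zeta)\,\EE^\ell_{r'}[\lambda^+_{r'}+(\zeta+\eta_1)\rho](f).
\end{equation}
The proposition then follows by applying (\ref{step}) $O(\theta)$ times.

Let $S\in\Omega_r^\ell$ and $R=1.1r$. Call a gap {\em short} if it is less than $r'$. Cut $S\cup\{0\}$ into {\em clusters} at the gaps longer than $R$. Define a random subset $\Theta S$ by treating the clusters independently as follows.
\begin{itemize}
\item A cluster with no short gap is unchanged.
\item Suppose a cluster has three particles and gaps $d_1,d_2$, at least one of them short. Keep the first particle and delete the second. Keep the third with probability $\alpha=\lambda^+(d_1)/(\lambda^+(d_1)+\lambda^+(d_2))$.
\item In any other cluster keep only the first particle.
\end{itemize}
Then $\Theta S\in\Omega^\ell_{r'}$, and $\Theta S=S$ when $S\in\Omega^\ell_{r'}$. Put $g(S)=Ef(\Theta S)$. This extends $f$, has the same supremum norm, and is pinned if $f$ is.

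\subsection{Proof of the one-step inequality}

Write $k=\lambda^+_r+\zeta\rho$. Then $k\le2B\rho$ everywhere, and $k\le(1+B\zeta)\lambda^+$ on $[r,R]$. Take an edge $(S,x)$ of length $d$. Let $G$ be the union of the one or two clusters containing $x$ and its left neighbor. Every gap of $G$, except perhaps the one ending at $x$, is at most $R$.

Deleting $x$ does not affect the other clusters. Use the same random image $Z$ of these clusters in $\Theta S$ and in $\Theta(S\setminus x)$, and apply Jensen's inequality in $Z$. Each particle deleted from these clusters lies within $R$ of its left neighbor. So for given $G,x,Z$, summing over $S$ gives total weight at most
\[ \mu(G\cup Z)\sum_{j\ge0}(\epsilon R(\ell+1))^j, \]
and the last sum is $1$ plus a tiny quantity. At the cost of this factor we may assume that $S=G\cup Z$, with no short gap outside $G$. Write $F(Y)=f(Y\cup Z)$, ignoring the particle at $0$. There are four cases.

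{\em Case 1: $G$ has no short gap.} Then $\nabla_\be g=\nabla_\be f$. These edges contribute $\EE^\ell_{r'}[k](f)$.

{\em Case 2: $G$ consists of two particles with a short gap.} Then $\nabla_\be g=0$.

{\em Case 3: $G=\{w<u<v\}$ is a single cluster with a short gap.} Let its gaps be $d_1,d_2$. Put $\Delta=F(\{w,v\})-F(\{w\})$. Put $\Delta'=0$ if $d_1$ is short, and $\Delta'=F(\{w,u\})-F(\{w\})$ otherwise. The gradients of $g$ along $(S,u)$ and $(S,v)$ are $-(1-\alpha)\Delta$ and $\alpha\Delta-\Delta'$. By the choice of $\alpha$,
\[ \lambda^+(d_1)(1-\alpha)^2+\lambda^+(d_2)\alpha^2=H(\lambda^+(d_1),\lambda^+(d_2)). \]
So the two edges together contribute at most
\[
(1+B\zeta)\,\mu(S)\Bigl[(1+\eta^{1/2})H(\lambda^+(d_1),\lambda^+(d_2))\Delta^2+2\eta^{-1/2}\lambda^+(d_2)\Delta'^2\Bigr].
\]
The pair $(d_1,d_2)$ is a split whose smaller part lies in $[r,r')$. Summing the first term over $u$ therefore gives the edge of length $L=v-w$ a coefficient at most
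\[ (1+B\zeta)(1+\eta^{1/2})(1-p)^{-1}\,(\lambda^+_{r'}(L)-\lambda^+_r(L)). \]
Together with Case 1 this is the main term of (\ref{step}). Now sum the second term over $v$. By Lemma \ref{Lrho}(c),
\[ \eta^{-1/2}\epsilon\sum_{r\le d_2\le R}\lambda^+(d_2)\le CB\eta^{-1/2}pr\rho(r)\le CB\eta^{1/2}\rho(d_1), \]
which is a tiny multiple of $\rho(d_1)$.

{\em Case 4: $G$ has a short gap, and either $|G|\ge4$, or $|G|=3$ and $d>R$.} Each outcome $Y$ of $\Theta G$ or of $\Theta(G\setminus x)$ is a proper subset of $G$ containing $\min G$. Join $Y$ to $\{\min G\}$ by deleting one particle at a time. The order is arbitrary, with one exception. If $|G|\ge4$ and $|G\setminus Y|=1$, then some gap of $G$ has both ends in $Y$, and we delete its right end first. By Cauchy--Schwarz, $(\nabla_\be g)^2$ is at most $C\ell$ times the sum of $(\nabla f)^2$ over the edges used. All these edges lie in $\Omega^\ell_{r'}$.

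Consider one of them, of length $L$, whose configuration lacks $i\ge1$ particles of $G$. Let $J(d)=d+0.96d^\circ$, and let $J^i$ be its $i$'th iterate. We claim
\begin{equation}\label{reach}
L\le J^i(d).
\end{equation}
If $|G|=3$, then $L\le d+r'\le J(d)$, because $d>1.1r$. If $|G|\ge4$ and $i=1$, our choice of first deletion gives $L\le\max(d,R)\le J(d)$. If $i\ge2$, then
\[ L\le\max(d,R)+iR\le d+0.96r+1.88(i-1)r\le J^i(d). \]
This proves (\ref{reach}).

Now fix this edge and $i$, and sum over the edges $(S,x)$ that use it. By (\ref{reach}) their lengths satisfy $d\ge d_0$, where $d_0$ is the least integer with $d_0\ge r$ and $J^i(d_0)\ge L$. There are at most $\ell$ choices for the rank of $x$ in $S$. Restore the $i$ missing particles from left to right. Each is specified by its left neighbor, in at most $\ell+1$ ways, and by its gap. The gap has at most $R$ values, unless the particle is $x$. If $x$ is missing, sum $\rho(d)$ over $d\ge d_0$ by Lemma \ref{Lrho}(b). If it is not, use $\rho(d)\le\rho(d_0)$ and $R\le Cd_0^\circ$. The total coefficient is at most
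\[
CB\ell^2(\ell+1)^i\epsilon^iR^{i-1}d_0^\circ\rho(d_0)\le B\ell^2(C\ell\eta)^i\rho(L),
\]
where we applied Lemma \ref{Lrho}(c) $i$ times. The sum over $i\ge1$ is a tiny multiple of $\rho(L)$. This proves (\ref{step}), and hence Proposition \ref{Pext}. \qed

\section{Proof of Theorem \ref{T1}}\label{sec-pf}

Let $\gamma_N=\gamma_N(p)$ be the minimum of $\EE(f)/\mu(f^2)$ over pinned $f\ne0$. By Lemma \ref{Lapp} in the Appendix, $1-p\le\gamma_N\tau_N\le1$, and there is a minimizer with $0\le f\le f(\{N\})$. By the same lemma and (\ref{AD}), $\gamma_N\ge\exp(-C\theta^2)$.

\begin{Proposition}\label{Ptwo}
Let $t$ be large, and let $p,p'$ have $\theta,\theta'\in[t,3t]$. Suppose that $\theta+\log_2\theta$ and $\theta'+\log_2\theta'$ differ by at most $2^{-t}$ modulo $1$. Let $t^{-1}\le K\le t^3$, $N=\lceil K/p\rceil$ and $N'=\lceil K/p'\rceil$. Then
\[ \gamma_N(p)/A(p)=(1+O(t^{-\delta}))\,\gamma_{N'}(p')/A(p'). \]
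\end{Proposition}

Keep these hypotheses and take $\ell=\lceil t^4\rceil$. If $f$ is the minimizer, a binomial tail bound and the bound $\mu(\{N\})\ge pe^{-2t^3}$ give
\begin{equation}\label{tail}
\sum_{S\ni N,\ |S|>\ell}(|S|+1)^2\mu(S)\le pe^{-2t^4},\qquad p\|f\|_\infty^2\le e^{2t^3}\mu(f^2).
\end{equation}
In particular, a pinned function $g$ on $\Omega_1^\ell$, extended by zero, satisfies
\begin{equation}\label{cut}
\EE(g)\le\EE_1^\ell[\lambda_1^+](g)+pe^{-2t^4}\|g\|_\infty^2 .
\end{equation}

\begin{Lemma}\label{Lmass}
For the minimizer $f$, configurations outside $\Omega^\ell_{r_2}$ contribute a tiny fraction of $\mu(f^2)$.
\end{Lemma}

{\em Proof.} Let $b=\lceil r_2\rceil$. The minimizer $f_b$ on $\{1,\ldots,b\}$ has $\mu(f_b^2)\le pf_b(\{b\})^2$. Lemma \ref{Lclean}, applied to the single clean edge $(\{b\},b)$, gives
\[ 1/\tau_b\ge\gamma_b\ge\lambda^-(b)/3\ge c\rho(r_2). \]
Next, the function $1_{(N\in S)}$ on $\Omega^\ell_{2r_2}$ has squared norm at least $p/2$. Extending it by Proposition \ref{Pext} and using (\ref{cut}) gives $\gamma_N\le CB\rho(2r_2)+2e^{-2t^4}$. So $\gamma_N\tau_b$ is tiny, by Lemma \ref{Lrho}(a).

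For $0\le y<N$ let $I=(y,y+b]\cap[1,N]$, and recall $x_0=1$. Then
\[ \mu(x_yf^2;\,S\cap I\ne\emptyset)\le2pb\,\mu(x_yf^2)+2\mu(x_y\var_If). \]
Apply the Poincar\'e inequality on $I$ and sum over $y$:
\[
\mu(f^2;\,S\notin\Omega_{r_2})\le2pb\,\mu((|S|+1)f^2)+2\tau_b\sum_{\be=(S,x):\,|\be|=1}(|S|+1)D(\be).
\]
The terms with $|S|\le\ell$ total at most $C\ell(pb+\tau_b\gamma_N)\mu(f^2)$. Configurations with $|S|>\ell$ are negligible by (\ref{tail}). \qed

\medskip
{\em Proof of Proposition \ref{Ptwo}.} By symmetry it suffices to prove ``$\le$''. Primes denote objects belonging to $p'$. Choose $n_2$ and $n_2'$ so that $s_*$ and $s_*'$ are within $2$ of $t^{1/10}$ and within $2^{-t}$ of each other.

We first relate the two lattices. Put $\beta=(N'-1)/(N-1)$, so that $\beta p'/p=1+O(t2^{-t})$. Take independent uniform variables $U_x$ on $(0,1)$, and define
\[ \psi(0)=0,\qquad\psi(N)=N',\qquad\psi(x)=\lceil\beta(x-U_x)\rceil\quad(0<x<N). \]
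This map sends a gap $L$ to a gap $L'$ with $|L'-\beta L|\le2(\beta+1)$. So it sends configurations and edges of $\Omega^\ell_{r_1}$ to those of $\Omega'^{\,\ell}_r$, where $r=\beta r_1-2(\beta+1)$. The ratio $r/r_1'$ differs from $1$ by a tiny amount.

For $0<x'<N'$ we have $\sum_xP(\psi(x)=x')=1/\beta$. Hence, up to a factor $1$ plus a tiny quantity, every $S'\in\Omega'^{\,\ell}_r$ containing $N'$ satisfies
\begin{equation}\label{weights}
\sum_{S\in\Omega^\ell_{r_1}}\frac{\mu(S)}pP(\psi S=S')\le\frac{\mu'(S')}{p'} .
\end{equation}
If $S'\in\Omega'^{\,\ell}_{r_2'}$ the reverse inequality holds in the same sense, because then every choice of preimages lies in $\Omega^\ell_{r_1}$.

Next we relate the rates. For each tiny $\zeta$ there is a tiny $\zeta'$ such that, for $r_1\le L\le N$ and $L'$ as above,
\begin{equation}\label{kernels}
\frac{\lambda^+_{r_1}(L)+\zeta\rho(L)}A\le(1+O(t^{-\delta}))\frac{\lambda'^+_r(L')+\zeta'\rho'(L')}{A'} .
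\end{equation}
To see this, note that on $[r_1/3,N]$ both $\rho/A$ and $\bar\rho/A$ are, up to tiny relative errors, functions of $pL$ and $s_*$ alone. Their logarithmic derivatives in these two variables are at most $\exp(t^{1/5})$, whereas $|pL-p'L'|=O(t^42^{-t})$. This handles the term $\zeta\rho$.

By Proposition \ref{Prates}(iii), we may replace $\lambda^+$ by $\bar\rho$ in the sum defining $\lambda^+_{r_1}$, and likewise for $p'$. After division by $A$ and $A'$, the two sums are Riemann sums with meshes $p$ and $p'$. Their integrands agree up to a tiny relative error, and their ranges differ by a set of length $O(t^42^{-t})$. Both sums vanish when $L>3r_1$. For smaller $L$ the integrands are at most $\exp(t^{1/5})\rho(L)/A$. This proves (\ref{kernels}).

Now let $f'$ be the minimizer for $\gamma_{N'}(p')$, normalized by $\mu'(f'^2)=p'$. Build a random pinned function $g$ on $\{1,\ldots,N\}$ in three steps.
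\begin{enumerate}
\item Restrict $f'$ to $\Omega'^{\,\ell}_{r_2'}$ and extend it to $\Omega'^{\,\ell}_r$ by Proposition \ref{Pext}.
\item Compose with $\psi$ to get a function on $\Omega^\ell_{r_1}$.
\item Extend this to $\Omega_1^\ell$ by Proposition \ref{Pext}, and then by zero.
\end{enumerate}
By Lemma \ref{Lmass} and the reverse inequality in (\ref{weights}), $E\mu(g^2)\ge(1-O(t^{-\delta}))p$. To bound the energy, use (\ref{cut}), (\ref{tail}) and Proposition \ref{Pext} for step 3. Use (\ref{weights}) and (\ref{kernels}) for step 2. Use Proposition \ref{Pext} and then Proposition \ref{Pcomp} for step 1. The result is
\[
E\,\EE(g)\le(1+O(t^{-\delta}))\frac A{A'}\,\frac p{p'}\,\EE'(f')+pe^{-t^4}
=p\Bigl[(1+O(t^{-\delta}))\frac A{A'}\gamma_{N'}(p')+e^{-t^4}\Bigr].
\]
Every realization satisfies $\gamma_N(p)\mu(g^2)\le\EE(g)$. Take expectations. The term $e^{-t^4}$ is negligible because $\gamma_N(p)\ge e^{-Ct^2}$. \qed

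\medskip
{\em Proof of Theorem \ref{T1}.} For (a), take $K=t^3$. Lemma \ref{Lapp}(c), with $h=\lceil t/p\rceil$ and $b=N-h$, gives $\tau(p)=(1+O(t^{-2}))\tau_N(p)$. Put $W(p)=\log(A(p)\tau(p))$. For $p,p'$ as in Proposition \ref{Ptwo} we obtain
\begin{equation}\label{cauchy}
|W(p)-W(p')|\le Ct^{-\delta}.
\end{equation}
Given $x\in\mathbb R$, let $p_j$ be the density for which $\theta+\log_2\theta=x+j$. Summing (\ref{cauchy}) over dyadic values of $t$ shows that $W(p_j)$ converges as $j\to\infty$. Call the limit $\log\Phi(x)$. Then $\Phi$ is positive and has period $1$, and the same summation gives
\[ W(p)=\log\Phi(\theta+\log_2\theta)+O(\theta^{-\delta}). \]
Finally, (\ref{cauchy}) shows that $|\log\Phi(x)-\log\Phi(x')|\le Ct^{-\delta}$ whenever $|x-x'|\le2^{-t}$. So $\Phi$ is continuous, and (a) is proved. For (b), repeat the argument with $K$ fixed and $W(p)=\log(A(p)\tau_{\lceil K/p\rceil}(p))$. \qed

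\appendix
\section{Appendix: background on finite intervals}

The following facts are of a standard kind. Part (b) uses the extension coupling of \cite{AD}. Part (c) is close to the bisection estimate of \cite{CMRT} and to the constrained Poincar\'e inequality of \cite{MT}.

\begin{Lemma}\label{Lapp}
(a) $\tau_N$ is non-decreasing in $N$, $\tau_N\le\tau$, and $1-p\le\gamma_N\tau_N\le1$.

(b) The minimum defining $\gamma_N$ is attained by a function with $0\le f\le f(\{N\})$.

(c) If $h\le b$ and $\xi:=(1-p)^h\le1/4$, then $\tau\le(1-\xi-\sqrt\xi)^{-2}(1+h/b)\,\tau_{b+h}$.
\end{Lemma}

{\em Proof.} (a) For $1\le L\le N$, the functions $u(x_1,\ldots,x_{L-1})(x_L-p)$ form a subspace invariant under the generator. These subspaces are orthogonal and span the mean-zero functions. On the $L$'th one the Rayleigh quotient is
\[ \bigl(\EE(u)+\mu(x_{L-1}u^2)\bigr)/\mu(u^2). \]
Shifting $u$ one site to the right does not increase this, because it only adds a constraint. So the minimum is non-increasing in $L$, and its value at $L=N$ is $1/\tau_N$. The pinned function $ux_N$ has the same quotient, except that $\mu(x_{N-1}u^2)$ is multiplied by $1-p$. Passing from $\{1,\ldots,N\}$ to $\mathbb Z$ also only adds a constraint, so $\tau_N\le\tau$.

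(b) By the Perron--Frobenius theorem, a minimizer is given on $\{S\ni N\}$ by
\[ f(S)=\lim_{s\to\infty}e^{\gamma_Ns}P_S(\mbox{site $N$ stays occupied during }[0,s]). \]
Run the processes started from $S$ and from $\{N\}$ with the same clocks and coins. By induction on $x$, they agree on $[1,x]$ from the first time that $x$ is refreshed in the second process. So site $N$ is emptied in the first process no later than in the second.

(c) Divide $\mathbb Z$ into blocks $B_j=(jb,(j+1)b]$. Let $P_j$ average over all blocks with index less than $j$, and put $\Delta_j=P_j-P_{j+1}$. Then $\var f=\sum_j\|\Delta_jf\|^2$. Let $\chi_j$ be the indicator that $(jb-h,jb]$ is empty. We have
\[ (1-\xi)\Delta_jf=\Delta_j((1-\chi_j)f)+\Delta_j((\chi_j-\xi)\Delta_{j-1}f). \]
The first term has squared norm at most $\mu((1-\chi_j)\var_{B_j}f)$. The second has norm at most $\sqrt\xi\,\|\Delta_{j-1}f\|$, by Cauchy--Schwarz in the block $B_{j-1}$. By Minkowski's inequality,
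\[ (1-\xi-\sqrt\xi)^2\,\var f\le\sum_j\mu((1-\chi_j)\var_{B_j}f). \]
Condition on the leftmost particle $y$ in $(jb-h,jb]$, and use the Poincar\'e inequality on $(y,(j+1)b]$. The $j$'th term is then at most $\tau_{b+h}$ times the part of $\EE(f)$ coming from sites in $(jb-h,(j+1)b]$. Averaging over the $b$ translates of the partition, each site is counted $1+h/b$ times. \qed

\end{document}
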